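\documentclass[11pt,oneside]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bR{\mathbb{R}}
\def\bS{\mathbb{S}}
\def\cT{\mathcal{T}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\title{Curvature of Vortex Lines and Criticality of the\\ Navier-Stokes Regularity Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\footnotesize
The known \emph{a priori} bounds for the 3D Navier-Stokes equations are super-critical. We show that they become critical as soon as one geometric quantity stays bounded: the total curvature $\int|\omega||\kappa|$ of the vortex lines in the region of intense vorticity. Nothing is assumed about the size of the solution. The derivatives of every order $k$ are then sparse at the critical exponent $\frac1{k+1}$, and a singularity can only be a Type I point, isolated at the singular time, at which the terminal vorticity is asymptotically radial. Two regularity criteria follow. The first is a scaling-invariant endpoint theorem for the vorticity direction $\xi$, with no smallness condition: there is no blow-up while $\int|\omega||\nabla\xi|$ is bounded. The second states that there is no blow-up while $\int|\omega||\kappa|^q$ is bounded for some $q>1$; in particular, vortex lines of bounded curvature cannot produce a singularity. The results are local and allow a smooth force.
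\end{abstract}

\section{Introduction}

The velocity $u$ and the pressure $p$ of a viscous incompressible fluid filling $\bR^3$, driven by a force $f$, obey the Navier-Stokes equations (NSE)
\begin{equation}\label{NSE}
u_t+(u\cdot\nabla)u=-\nabla p+\Delta u+f,\qquad \dv u=0 .
\end{equation}
The vorticity $\omega=\curl u$ satisfies
\begin{equation}\label{vort}
\omega_t+(u\cdot\nabla)\omega=(\omega\cdot\nabla)u+\Delta\omega+\curl f .
\end{equation}
The system is preserved when $u$, $p$, $f$ are replaced by $\lambda u$, $\lambda^2p$, $\lambda^3f$, evaluated at $(\lambda x,\lambda^2t)$. The classical regularity criteria are at best invariant under this scaling, whereas the \emph{a priori} bounds scale like the energy. This mismatch is the `scaling gap'.

Gruji\'c and Xu \cite{GX}, building on \cite{BFG}, measured the gap through spatial intermittency.

\begin{definition}
A set $S\subset\bR^3$ is \emph{$\delta$-sparse around $x$ at scale $r$} if $|S\cap B_r(x)|\le\delta|B_r(x)|$.
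\end{definition}

They showed that the super-level sets of the components of $D^ku$ are \emph{a priori} sparse at a scale of order $\|D^ku\|_\infty^{-1/(k+3/2)}$. They also gave a regularity criterion at a small multiple of the critical scale $\|D^ku\|_\infty^{-1/(k+1)}$. The two exponents merge as $k\to\infty$. However, Albritton and Bradshaw \cite{AB} observed that the first one has the homogeneity of the energy for every $k$. Moreover, the recent construction of a singularity with a smooth force \cite{OAI} (see also \cite{LR}) shows that no argument which tolerates such a force can prove regularity unconditionally.

It is therefore natural to ask which feature of the flow is responsible for the gap. A candidate appears in the introduction of \cite{GX}, following \cite{G16}. If the intense vorticity lies in filaments of length $O(1)$, then Constantin's $L^1$ bound on $\omega$ \cite{C90} forces their thickness down to the critical scale. This suggests looking at the vortex lines themselves.

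\begin{definition}
On $\{\omega\neq0\}$ let $\xi=\omega/|\omega|$ be the vorticity direction and $\kappa=(\xi\cdot\nabla)\xi$ the curvature vector of the vortex lines. Given a ball $B$ and a threshold $\Lambda\ge1$, let
\[
G(t)=\{x\in B:\ |\omega(x,t)|>\Lambda\}.
\]
The \emph{total curvature} of the intense vortex lines is $\int_{G(t)}|\omega||\kappa|\,dx$.
\end{definition}

Since $|\omega|\,dx$ is circulation times arclength, this is the angle through which the lines turn, weighted by circulation. It is scaling-invariant. A ring of circulation $\Gamma$ contributes $2\pi\Gamma$ whatever its radius. A straight filament contributes nothing, however thin and strong it is.

Geometric criteria originate with Constantin and Fefferman \cite{CF}, who proved regularity when $\xi$ is Lipschitz on $G(t)$. Beir\~ao da Veiga and Berselli \cite{BB} lowered this to $\frac12$-H\"older continuity, and to $\nabla\xi\in L^a_tL^b_x$ with $\frac2a+\frac3b=\frac12$; the scaling-invariant relation would be $\frac2a+\frac3b=1$. Weaker conditions suffice if the solution is assumed in advance to be of critical size, see Giga and Miura \cite{GM} and Gruji\'c \cite{G26}. Lei, Ren and Tian \cite{LRT} need no such assumption, but require $\xi$ to stay in a fixed double cone. All of these conditions compare the directions of different vortex lines. For the Euler equations, $\kappa$ and $\dv\xi$ were used by Deng, Hou and Yu \cite{DHY}, together with bounds on the velocity.

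The results of this paper are collected in the following table. The precise statements are Theorems \ref{th:crit} and \ref{th:main}.

\begin{center}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|p{5.6cm}|p{7.6cm}|}
\hline
Quantity bounded up to time $T$ & Conclusion\\ \hline
$\int_{G}|\omega||\kappa|$ & Type I bounds; sparseness at the exponent $\frac1{k+1}$ for every $k$; at a singular point, the blow-up limits of $\omega(T)$ are nonzero radial fields\\ \hline
$\int_{G}|\omega||\nabla\xi|$, or only $\int_G|(\xi\cdot\nabla)\omega|$ & regularity\\ \hline
$\int_{G}|\omega||\kappa|^q$ for some $q>1$ & regularity\\ \hline
\end{tabular}
\end{center}

The second row is a counterpart, for the vorticity direction, of the $L^\infty_tL^3_x$ theorem of Escauriaza, Seregin and \v{S}ver\'ak \cite{ESS}. It is scaling-invariant and the bound may be large. It allows $\xi$ to be discontinuous and the vortex lines to close up at arbitrarily small scales. For example, it holds \emph{a priori} for unforced axisymmetric flows without swirl, where $\int|\omega||\nabla\xi|\,dx=\int|\omega|\,r^{-1}dx$ is nonincreasing in time. The third row contains the Constantin-Fefferman theorem and places no restriction on how $\xi$ varies across the lines.

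Both criteria involve the quantities that are controlled \emph{a priori} in \cite{C90,CF}. On $G$, only the exponents in time differ.

\begin{center}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|p{5.2cm}|p{5.2cm}|}
\hline
Regularity class & A priori bound\\ \hline
$|\omega||\nabla\xi|\in L^\infty_tL^1_x$ & $|\omega||\nabla\xi|\in L^2_tL^1_x$\\ \hline
$|\omega||\kappa|^2\in L^\infty_tL^1_x$ & $|\omega||\kappa|^2\in L^1_tL^1_x$\\ \hline
\end{tabular}
\end{center}

\begin{remark}
These results are conditional, and they do not decide whether an unforced flow can blow up. Unconditionally, they say that the total curvature is unbounded at every singularity which is not of Type I, and that $\int_G|\omega||\nabla\xi|$ is unbounded at every singularity.
\end{remark}

The proof has three steps. First, the vortex lines can leave $G(t)$, and nothing is assumed about them outside it. We show that the weak vorticity carries a bounded amount of curvature at \emph{every} time (Theorem \ref{th:weak}). Here, in the spirit of \cite{GX}, the gain comes from derivatives of high order.

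Second, the vortex lines at a fixed time form a varifold whose first variation is $|\omega|\kappa$. Allard's monotonicity formula \cite{Al} then upgrades the $L^1$ bound on $\omega$ to a critical Morrey bound, and forces the terminal vorticity to be asymptotically radial.

Third, suppose the vortex lines of a blow-up limit are straight. Then the vorticity near the singular point can be read off from a shell on which the flow is regular. It therefore varies too slowly in time to sustain a singularity. This rigidity makes the blow-up limits bounded at spatial infinity, which allows backward uniqueness to be applied. The passage from a flux bound to Type I estimates, and the use of regular shells, have a precedent in \cite{LRT}.

\medskip

Throughout, $f$ is divergence-free and lies in $C([0,T];H^m)$ for every $m$, and $u$ is a solution of \eqref{NSE} lying in $C([0,T);H^m)$ for every $m$. The pressure is $p=(-\Delta)^{-1}\partial_i\partial_j(u_iu_j)$. A general smooth force with compact support is covered after applying the Leray projection. By the energy inequality,
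\begin{equation}\label{energy}
u\in L^\infty_tL^2_x\cap L^2_t\dot H^1_x\cap L^{10/3}_{t,x},\qquad p\in L^{5/3}_{t,x}.
\end{equation}

\section{Weak vorticity estimated at level $k$}

We begin by recalling the local theory. For $z=(x,t)$ let $Q_r(z)=B_r(x)\times(t-r^2,t)$; the center is omitted when it is the origin. Set
\begin{gather*}
A(z,r)=\frac1r\operatorname*{ess\,sup}_{t-r^2<s<t}\int_{B_r(x)}|u(s)|^2,\qquad
E(z,r)=\frac1r\iint_{Q_r(z)}|\nabla u|^2,\\
F(z,r)=\frac1{r^2}\iint_{Q_r(z)}|u|^3,\qquad
Y(z,r)=F(z,r)+\frac1{r^2}\iint_{Q_r(z)}|p|^{3/2}.
\end{gather*}
A point $z$ is \emph{regular} if $u$ is bounded on some $Q_r(z)$, and \emph{singular} otherwise. Suitable weak solutions are understood as in \cite{LS}. The letter $c$ denotes absolute constants. The letter $C$ denotes constants which may depend on the solution and on fixed parameters, but not on the time, the center or the radius.

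\begin{theorem}[\cite{CKN,LS}]\label{th:CKN}
There is $\epsilon_0>0$ with the following property. Let $(u,p)$ be a suitable weak solution in $Q_r(z)$, with a divergence-free force such that $r^{3+j}|\nabla^jf|\le\epsilon_0$ for $j\le10$.
\begin{enumerate}
\item[(a)] If $Y(z,r)\le\epsilon_0$, then $|\nabla^ju|\le c\,r^{-1-j}$ on $Q_{r/2}(z)$ for $j\le9$.
\item[(b)] The singular points, including those at the top time of the cylinder, have one-dimensional parabolic Hausdorff measure zero.
\end{enumerate}
\end{theorem}

The bounds on the derivatives in (a) follow from the bound on $u$ by Serrin's interior estimates for \eqref{vort}; see \cite{Se62} and \cite[Proposition 2.1]{NRS}. The next lemma records the standard consequences of the local energy inequality and of the equation for the pressure, see \cite[Chapter 6]{Ser}.

\begin{lemma}\label{le:std}
In the setting of Theorem \ref{th:CKN}, for $0<\theta\le1$,
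\begin{align}
A(z,r/2)+E(z,r/2)&\le c\,(1+Y(z,r)),\label{LEI}\\
Y(z,\theta r)&\le c\,\theta\,Y(z,r)+c\,\theta^{-2}F(z,r).\label{decay}
\end{align}
\end{lemma}

All our hypotheses are local and survive translations and dilations. We may therefore normalize once and for all. The point under study is the origin, the possible singular time is $t=0$, and the solution is defined on $[-6,0)$. The force satisfies $|\nabla^jf|\le\epsilon_0$ for $j\le10$, and
\[
G(t)=\{x\in B_4:\ |\omega(x,t)|>\Lambda\},\qquad -4<t<0 .
\]

\begin{lemma}[Constantin \cite{C90}]\label{le:L1}
$\displaystyle\sup_{-4<t<0}\int_{B_4}|\omega(t)|\,dx<\infty$.
\end{lemma}

\begin{proof}
By \eqref{vort}, the function $w=(1+|\omega|^2)^{1/2}$ satisfies
\[
w_t+u\cdot\nabla w-\Delta w\le|\nabla u||\omega|+|\curl f|.
\]
Test with a cutoff $\phi(x)$ equal to $1$ on $B_4$ and integrate from time $-5$. The terms $\phi|\nabla u||\omega|$ and $(|u||\nabla\phi|+|\Delta\phi|)w$ are integrable in space-time by \eqref{energy}.
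\end{proof}

The following one-dimensional estimate uses polynomial approximation in the manner of Yomdin \cite{Yo}.

\begin{lemma}\label{le:1D}
Let $I$ be an interval of length $\ell$, let $k\ge2$ and $N>0$, and let $g\in C^k(I)$ satisfy $|g^{(k)}|\le N\ell^{-k}$. Then
\[
\int_{I\cap\{|g|\le\Lambda\}}|g'|\le4k\Lambda\bigl(1+(N/\Lambda)^{1/k}\bigr).
\]
\end{lemma}

\begin{proof}
Divide $I$ into $\lceil(N/\Lambda)^{1/k}\rceil$ intervals of equal length $h$. On each of them, the Taylor polynomial $P$ of degree $k-1$ satisfies $|g-P|\le\Lambda$ and $|g'-P'|\le\Lambda/h$. A nonconstant $P$ takes each value at most $k-1$ times. Hence each interval contributes at most
\[
\Lambda+\int_{\{|P|\le2\Lambda\}}|P'|\le\Lambda+4(k-1)\Lambda .\qedhere
\]
\end{proof}

We can now prove the \emph{a priori} estimate which is the goal of this section.

\begin{theorem}\label{th:weak}
For every $\Lambda\ge1$,
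\[
\sup_{-4<t<0}\ \int_{B_4\cap\{|\omega(t)|\le\Lambda\}}|\nabla\omega(t)|\,dx\le C\Lambda .
\]
\end{theorem}

\begin{proof}
Fix $t$, and consider the dyadic cubes of side $\ell\le\frac14$ which meet $B_4$. Call such a cube, with center $y$, \emph{good} if
\[
\iint_{Q_{4\ell}(y,t)}\bigl(|u|^{10/3}+|p|^{5/3}\bigr)\le\epsilon_1\ell^{5/3}.
\]
Here $\epsilon_1$ is an absolute constant so small that H\"older's inequality gives $Y((y,t),4\ell)\le\epsilon_0$. By Theorem \ref{th:CKN}(a), on a good cube
\[
|\nabla^k\omega(t)|\le c\,\ell^{-2-k},\qquad k\le8 .
\]

For a given $\ell$ the cylinders have bounded overlap. So by \eqref{energy} there are at most $C\ell^{-5/3}$ bad cubes of side $\ell$. Since $u$ and $p$ are bounded up to time $t$, all sufficiently small cubes are good. Hence $B_4$ is covered by the maximal good cubes. Each of these has side $\frac14$ or has a bad parent, so at most $C\ell^{-5/3}$ of them have side $\ell$.

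In a good cube, apply Lemma \ref{le:1D} with $N=c\,\ell^{-2}$ to each component of $\omega$ on each segment parallel to a coordinate axis. The cube contributes at most $c\Lambda\ell^{2-2/k}$ to the integral. Summing over the cubes gives
\[
\int_{B_4\cap\{|\omega|\le\Lambda\}}|\nabla\omega|\le C\Lambda\sum_{\ell\ \mathrm{dyadic},\ \ell\le1/4}\ell^{\,\frac13-\frac2k},
\]
and the series converges for $k=7$.
\end{proof}

\begin{remark}
By the coarea formula, Theorem \ref{th:weak} bounds the area of the surfaces $\{|\omega|=s\}\cap B_4$, averaged over $s\le\Lambda$, uniformly in time. The bound in \cite{C90} is also averaged in time. A sharper count of bad cubes at a fixed time is contained in the work of Yang \cite{Ya}; the crude count suffices here because $k$ can be taken large.
\end{remark}

\section{Zero Scaling Gap and Endpoint Regularity}

In the first part of this section we show that bounded total curvature implies critical bounds. In the second part we analyze the blow-up limits and prove the main theorem. We will need the following result.

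\begin{proposition}[{\cite[Theorems 4.1 and 5.1]{ESS}}]\label{pr:ESS}
Let $v$ be a continuous vector field on $D\times(t_1,t_2]$. Suppose that $v$, $\nabla v$, $\nabla^2v$, $v_t$ are bounded and that $|v_t-\Delta v|\le C(|v|+|\nabla v|)$.
\begin{enumerate}
\item[(a)] If $D$ is a half-space and $v(\cdot,t_2)=0$, then $v\equiv0$.
\item[(b)] If $D$ is a ball and $v$ vanishes on $D'\times(t_1,t_2]$ for a concentric ball $D'\subset D$, then $v(\cdot,t_2)=0$ in $D$.
\end{enumerate}
\end{proposition}

From now on, integrals involving $\xi$ or $\kappa$ are taken over the regular points at which $\omega\ne0$. The geometry enters through one identity.

\begin{lemma}\label{le:var}
Let $\omega$ be a divergence-free $C^1$ field on an open set $O$, and let $\Psi=\Psi(x,e)\in C^1_c(O\times\bS^2)$. Then
\begin{equation}\label{var}
\int\omega\cdot(\nabla_x\Psi)(x,\xi)\,dx=-\int|\omega|\,\kappa\cdot(\nabla_e\Psi)(x,\xi)\,dx .
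\end{equation}
\end{lemma}

\begin{proof}
The map $(x,w)\mapsto\Psi(x,w/|w|)\,w$, extended by zero at $w=0$, is locally Lipschitz. Hence $W=\Psi(x,\xi)\,\omega$ is Lipschitz with compact support, and $\int\dv W=0$. On $\{\omega=0\}$ we have $W=0$, so $\nabla W=0$ almost everywhere on this set. Elsewhere
\[
\dv W=\omega\cdot\nabla_x\Psi+|\omega|\,\kappa\cdot\nabla_e\Psi .\qedhere
\]
\end{proof}

For $y\in\bR^3$ and a set $D$, define the \emph{tilt} of $\omega$ about $y$ by
\[
\cT(\omega;y,D)=\int_D|\omega|\,\frac{|(x-y)\times\xi|^2}{|x-y|^3}\,dx .
\]
It is scaling-invariant, and it vanishes exactly when $\omega$ is radial about $y$ in $D$.

\begin{theorem}[Criticality]\label{th:crit}
Suppose that
\begin{equation}\label{K}
\sup_{-4<t<0}\int_{G(t)}|\omega||\kappa|\,dx<\infty .
\end{equation}
Then there is a constant $M$ for which the following hold.
\begin{enumerate}
\item[(a)] For all $-4<t<0$, $y\in\bR^3$ and $r>0$,
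\begin{equation}\label{morrey}
\int_{B_4}|\omega||\kappa|\le M,\qquad \frac1r\int_{B_r(y)\cap B_3}|\omega|\le M,\qquad \cT(\omega;y,B_3)\le M .
\end{equation}
\item[(b)] The solution is of Type I: $(A+E+Y)(z,r)\le M$ for all $z\in B_1\times(-1,0]$ and $r\le\frac12$.
\item[(c)] Let $k\ge0$, $\lambda\in(0,1)$ and $\delta\in(\frac1{1+\lambda},1)$. There is a constant $C_k$ with the following property. For $-1<t<0$ and every component $g$ of $D^ku(t)$, the sets $\{\pm g>\lambda\|D^ku(t)\|_\infty\}$ are $\delta$-sparse around every $x\in B_1$ at the scale
\[
r=C_k\|D^ku(t)\|_\infty^{-\frac1{k+1}},
\]
provided $r\le\frac14$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Since $|\omega||\kappa|\le|\nabla\omega|$, Theorem \ref{th:weak} extends the bound \eqref{K} from $G(t)$ to all of $B_4$. Choose a cutoff $0\le\chi\le1$, supported in $B_4$ and equal to $1$ on $B_3$. Apply \eqref{var} with
\[
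\Psi(x,e)=\chi(x)\,e\cdot X(x),\qquad X(x)=\frac{x-y}{(r^2+|x-y|^2)^{1/2}} .
\]
We have $|X|\le1$ and, for $|e|=1$,
\[
e\cdot(e\cdot\nabla)X=\frac{r^2+|(x-y)\times e|^2}{(r^2+|x-y|^2)^{3/2}} .
\]
Together with Lemma \ref{le:L1}, this gives
\[
\int_{B_3}|\omega|\,\frac{r^2+|(x-y)\times\xi|^2}{(r^2+|x-y|^2)^{3/2}}\,dx\le\int_{B_4}\bigl(|\omega||\kappa|+|\nabla\chi||\omega|\bigr)\le C .
\]
Restricting the integral to $B_r(y)$ yields the second bound in \eqref{morrey}. Letting $r\to0$ yields the third.

\smallskip

(b) Fix $t\in(-4,0)$ and write $u=\curl(-\Delta)^{-1}(\omega\mathbf 1_{B_3})+h$. The field $h$ is harmonic in $B_3$. It is bounded in $L^1(B_3)$ by \eqref{energy} and Lemma \ref{le:L1}, so $|h|\le C$ on $B_2$.

Let $x\in B_1$ and $r\le\frac12$, and let $m$ be the maximal function of $\omega\mathbf 1_{B_{2r}(x)}$. For $y\in B_r(x)$ we split the Biot-Savart integral at a distance $\sigma\le r$ from $y$, as in Hedberg \cite{He}. By \eqref{morrey},
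\[
|u(y)|\le C\bigl(\sigma\,m(y)+\sigma^{-1}+1\bigr).
\]
The choice $\sigma=\min\{r,m(y)^{-1/2}\}$ gives $|u|\le C(m^{1/2}+r^{-1})$ on $B_r(x)$. By the maximal inequality in $L^2$,
\[
\int_{B_r(x)}|u|^4\le C\Bigl(\int_{B_{2r}(x)}|\omega|^2+\frac1r\Bigr).
\]
Integrating in time and using H\"older's inequality, we obtain
\[
F(z,r)\le C\bigl(1+E(z,2r)\bigr)^{3/4},\qquad z\in B_1\times(-1,0],\quad r\le\tfrac12 .
\]

Now let $r\le1$. The last bound and \eqref{LEI} give $F(z,r/4)\le C(1+Y(z,r))^{3/4}$. Since $Y(z,r/4)\le16\,Y(z,r)$, it follows from \eqref{decay} that
\[
Y(z,\theta r/4)\le c\,\theta\,Y(z,r)+C\theta^{-2}\bigl(1+Y(z,r)\bigr)^{3/4}\le\tfrac12Y(z,r)+C,
\]
where we fixed a small $\theta$ and used Young's inequality. By \eqref{energy}, $Y(z,1)\le C$. Iteration bounds $Y(z,r)$ for all $r\le1$, and \eqref{LEI} then bounds $A$ and $E$.

\smallskip

(c) We follow the duality argument of \cite{BFG,GX}. Put $N=\|D^ku(t)\|_\infty$ and $\gamma=\frac12(\delta(1+\lambda)-1)>0$. Take a cutoff $0\le\phi\le1$ equal to $1$ on $B_r(x)$, supported in the concentric ball of volume $(1+\gamma)|B_r|$, and satisfying $|\nabla^k\phi|\le Cr^{-k}$. If $\{g>\lambda N\}$ is not $\delta$-sparse around $x$ at scale $r$, then
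\[
\int g\phi\ge\bigl(\lambda\delta-(1-\delta)-\gamma\bigr)N|B_r|=\gamma N|B_r| .
\]
On the other hand, $k$ integrations by parts and the bound on $A$ give $|\int g\phi|\le Cr^{2-k}$. Thus $r^{k+1}N\le C$, which fails if $C_k$ is large. The same argument applies to $-g$.
\end{proof}

We record a consequence of Type I bounds. Suppose a suitable weak solution satisfies $Y\le M$ on all small cylinders near $z$, and $|u|\le L$ on $Q_r(z)$. By \eqref{decay},
\begin{equation}\label{small}
Y(z,\theta r)\le c\,\theta M+c\,\theta^{-2}L^3r^3 .
\end{equation}
This is less than $\epsilon_0$ if $\theta=\theta(M)$ is small and $r\le r(M,L)$. Since $Y$ is continuous in $z$, Theorem \ref{th:CKN}(a) shows that the regular set is relatively open in $\{t\le0\}$. It also shows that $\nabla^ju$, $j\le9$, is locally bounded on the regular set, with bounds depending only on $M$, $L$ and the size of the neighborhood. By \eqref{vort}, $\omega$ and $\nabla\omega$ are then locally Lipschitz in $(x,t)$ on this set. In particular, the \emph{terminal vorticity} $\omega(x,0)$ is defined at the regular points $(x,0)$.

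\medskip

We can now state the main result.

\begin{theorem}[Endpoint Regularity]\label{th:main}
\textup{(A)} Suppose that \eqref{K} holds and that the origin is singular. Then:
\begin{enumerate}
\item[(i)] The curvature concentrates at the origin,
\[
\liminf_{r\to0}\ \frac1{r^2}\int_{-r^2}^0\int_{B_r\cap G(t)}|\omega||\kappa|\,dx\,dt>0 .
\]
\item[(ii)] The origin is isolated among the singular points at time $0$. Every sequence $r_n\to0$ has a subsequence along which
\begin{equation}\label{monopole}
r_n^2\,\omega(r_nx,0)\longrightarrow a\Bigl(\frac x{|x|}\Bigr)\frac{x}{|x|^3}\qquad\text{in }C^1_{loc}(\bR^3\setminus\{0\}),
\end{equation}
for some scalar function $a\not\equiv0$ on $\bS^2$.
\end{enumerate}
\textup{(B)} The origin is regular if either
\begin{equation}\label{H1}
\sup_{-4<t<0}\int_{G(t)}|(\xi\cdot\nabla)\omega|\,dx<\infty
\end{equation}
or, for some $q>1$,
\begin{equation}\label{H2}
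\sup_{-4<t<0}\int_{G(t)}|\omega||\kappa|^q\,dx<\infty .
\end{equation}
In particular, it is regular if $\sup_t\int_{G(t)}|\omega||\nabla\xi|\,dx<\infty$, or if $\kappa$ is bounded on $G(t)$ uniformly in $t$. If one of these conditions holds near every point of $\bR^3\times\{0\}$, with any neighborhood and any threshold, then $t=0$ is not a blow-up time.
\end{theorem}

The proof rests on three lemmas about the following class of solutions.

\begin{definition}
A \emph{limit flow} is a suitable weak solution $U$ of the unforced NSE on $\bR^3\times(-\infty,0)$ such that $(A+E+Y)(z,r)\le M$ for all $z\in\bR^3\times(-\infty,0]$ and all $r>0$. Its vorticity, direction and curvature are denoted by $\omega_U$, $\xi_U$, $\kappa_U$.
\end{definition}

This class is preserved by dilations, by translations in space, and by passing from $U(x,t)$ to $U(x,t+t_0)$ with $t_0\le0$. Note also that
\begin{equation}\label{harm}
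\omega_U(t)=0\quad\Longrightarrow\quad U(t)=0\qquad\text{for almost every }t .
\end{equation}
Indeed, $U(t)$ is then harmonic and $\int_{B_R}|U(t)|^2\le MR$ for large $R$.

The first lemma is standard, compare \cite{RS}.

\begin{lemma}\label{le:comp}
Let $u_n$ be suitable weak solutions whose forces tend to zero uniformly, together with ten spatial derivatives. Suppose that, for each $R$ and all large $n$, $u_n$ is defined on $Q_R$ and satisfies $A+E+Y\le M$ on all cylinders contained in $Q_R$. Then a subsequence converges, in $L^3(Q_R)$ for every $R$, to a limit flow $U$.

Each regular point of $U$ has a neighborhood in $\{t\le0\}$ on which the $u_n$ are uniformly bounded for large $n$, and on which $(\omega_n,\nabla\omega_n)\to(\omega_U,\nabla\omega_U)$ uniformly.
\end{lemma}

\begin{proof}
The first statement is the usual compactness of suitable weak solutions, by the Aubin-Lions lemma; see \cite{LS,Ser}. The bounds pass to the limit by lower semicontinuity.

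Let $|U|\le L$ near $z$, and let $r$ be small. Then $F_n(z',r)\le cL^3r^3+o(1)$ uniformly for $z'$ near $z$. As in \eqref{small}, we can fix $\theta$ and $r$ so that $Y_n(z',\theta r)<\epsilon_0$ for these $z'$ and all large $n$. Theorem \ref{th:CKN}(a) and \eqref{vort} give uniform bounds on $u_n$ and uniform Lipschitz bounds on $\omega_n$ and $\nabla\omega_n$. The Arzel\`a-Ascoli theorem completes the proof.
\end{proof}

Two consequences will be used repeatedly. If the origin is singular for every $u_n$, then it is singular for $U$. Also, by Fatou's lemma, the integrals of $|\omega||\kappa|$ and the tilt are lower semicontinuous under this convergence, including at $t=0$.

\begin{lemma}[Straight vortex lines]\label{le:straight}
Let $U$ be a limit flow with $\iint_{Q_1}|\omega_U||\kappa_U|=0$. Then the origin is regular.
\end{lemma}

\begin{proof}
\emph{Step 1: a regular shell.} By Theorem \ref{th:CKN}(b), some sphere $\{|x|=R\}\times\{0\}$ with $0<R<1$ consists of regular points. By compactness, there are $0<R_1<R_2<1$ and $\eta\in(0,1)$ such that $\{R_1\le|x|\le R_2\}\times[-\eta,0]$ is regular. On this set,
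\begin{equation}\label{lip}
|\omega_U(x,t)-\omega_U(x,t')|\le C|t-t'| .
\end{equation}
Theorem \ref{th:CKN}(b) also shows that for almost every $t\in(-\eta,0)$ all points of $\overline{B_1}\times\{t\}$ are regular. We call such times \emph{good}. At a good time, $\omega_U$ is $C^1$ in $B_1$, and $\kappa_U=0$ wherever $\omega_U\neq0$.

\smallskip

\emph{Step 2: the shell determines the core.} Let $\chi$ be a cutoff equal to $1$ on $B_{R_1}$ and supported in $B_{R_2}$. Fix a vector field $\varphi\in C_c^\infty(\bR^3)$ and set $\varphi_r(x)=r^{-1}\varphi(x/r)$. We take $r$ so small that $\varphi_r$ is supported in $B_{R_1}$. Define
\[
\Phi(x,e)=\int_0^\infty e\cdot\varphi_r(x-se)\,ds,\qquad\text{so that}\qquad e\cdot\nabla_x\Phi=e\cdot\varphi_r(x).
\]
For $|x|\le1$, the integrand is supported in a set of $s\le2$ of length at most $Cr$. Hence $|\Phi|\le C$ and $|\nabla_e\Phi|\le C/r$.

At a good time, \eqref{var} with $\Psi=\chi\Phi$ reads
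\[
\int\omega_U\cdot\varphi_r\,dx=-\int\nabla\chi\cdot\omega_U\ \Phi(x,\xi_U)\,dx .
\]
The integral on the right is over the shell. The map $w\mapsto w\,\Phi(x,w/|w|)$ is Lipschitz with constant $C/r$. By \eqref{lip}, for good times $t$ and $t'$,
\begin{equation}\label{slow}
\Bigl|\int\bigl(\omega_U(t)-\omega_U(t')\bigr)\cdot\varphi_r\,dx\Bigr|\le\frac Cr\,|t-t'| .
\end{equation}

\smallskip

\emph{Step 3: the next blow-up is stationary.} Suppose the origin is singular, and let $U^r(x,t)=rU(rx,r^2t)$. By Lemma \ref{le:comp}, $U^r$ converges along a sequence $r\to0$ to a limit flow $V$ which is singular at the origin. We have
\[
\int\omega_{U^r}(t)\cdot\varphi\,dx=\int\omega_U(r^2t)\cdot\varphi_r\,dx .
\]
So \eqref{slow} gives, for almost all $t,t'\in(-\eta/r^2,0)$,
\[
\Bigl|\int\bigl(\omega_{U^r}(t)-\omega_{U^r}(t')\bigr)\cdot\varphi\,dx\Bigr|\le Cr|t-t'| .
\]
Since $\varphi$ is arbitrary, $\omega_V$ does not depend on time. The bound on $E$ now gives $R^2\int_{B_R}|\omega_V|^2\le2MR$ for every $R$, so $\omega_V=0$. By \eqref{harm}, $V=0$, a contradiction.
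\end{proof}

\begin{lemma}[Terminal vorticity]\label{le:terminal}
Let $U$ be a limit flow with $\int_{-3}^0\int_{\bR^3}|\omega_U||\kappa_U|<\infty$. If $\omega_U(x,0)=0$ at every regular point $(x,0)$, then the origin is regular.
\end{lemma}

\begin{proof}
We first claim that $U$ is bounded on $\{|x|>R\}\times(-2,0)$ for some $R$. Otherwise there are points $z_j=(x_j,t_j)$, with $|x_j|\to\infty$ and $t_j\in[-2,0]$, such that $\|U\|_{L^\infty(Q_{1/j}(z_j))}\ge j$. By Lemma \ref{le:comp}, a subsequence of the translates $U(z_j+\cdot)$ converges to a limit flow $V$, and the origin is singular for $V$. But
\[
\iint_{Q_1}|\omega_V||\kappa_V|\le\liminf_{j\to\infty}\iint_{Q_1(z_j)}|\omega_U||\kappa_U|=0 .
\]
This contradicts Lemma \ref{le:straight} and proves the claim.

By \eqref{small} and Theorem \ref{th:CKN}(a), the derivatives $\nabla^jU$, $j\le9$, are bounded on $\{|x|>R+1\}\times(-1,0)$. By \eqref{vort}, $\omega_U$ satisfies there the hypotheses of Proposition \ref{pr:ESS}, and it vanishes at $t=0$. The exterior of a ball is a union of half-spaces. So part (a) gives $\omega_U=0$ on $\{|x|>R+1\}\times(-1,0)$.

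Let $D$ be a ball containing $B_{R+2}$ and centered at a point outside $B_{R+2}$. For almost every $t_2\in(-1,0)$, the set $\overline D\times\{t_2\}$ is regular, and hence so is $\overline D\times[t_1,t_2]$ for some $t_1\in(-1,t_2)$. Part (b) gives $\omega_U(t_2)=0$ in $D$, and therefore in $\bR^3$. By \eqref{harm}, $U=0$ on $\bR^3\times(-1,0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
(A) Let $r_n\to0$ and $u_n(x,t)=r_nu(r_nx,r_n^2t)$. By Theorem \ref{th:crit}(b) and Lemma \ref{le:comp}, a subsequence converges to a limit flow $U$ which is singular at the origin. By \eqref{morrey} and lower semicontinuity,
\begin{equation}\label{KU}
\int_I\int_{\bR^3}|\omega_U||\kappa_U|\le M|I|\qquad\text{for every bounded interval }I\subset(-\infty,0).
\end{equation}

\emph{Proof of (i).} Suppose that (i) fails, and choose $r_n$ along which the average in (i) tends to zero. The threshold for $u_n$ is $r_n^2\Lambda$, which tends to $0$. So at each regular point where $\omega_U\ne0$, the vorticity $\omega_n$ eventually exceeds the threshold. Fatou's lemma gives $\iint_{Q_1}|\omega_U||\kappa_U|=0$, contradicting Lemma \ref{le:straight}.

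\smallskip

\emph{Proof of (ii).} Letting $t\to0$ in \eqref{morrey}, we obtain $\cT(\omega(0);y,B_1)\le M$ for every $y$. Taking $y=r_ny'$ and passing to the limit gives
\begin{equation}\label{tiltU}
\cT(\omega_U(0);y',\bR^3)\le M\qquad\text{for every }y'\in\bR^3 .
\end{equation}
For $y=0$ there is more. Since $\cT(\omega(0);0,B_1)$ is a convergent integral, for each $R$ we have
\[
\cT(\omega_n(0);0,B_R)=\cT(\omega(0);0,B_{r_nR})\longrightarrow0 .
\]
Therefore
\begin{equation}\label{radial}
x\times\omega_U(x,0)=0\qquad\text{at every regular point }(x,0).
\end{equation}

We claim that every point $(x_1,0)$ with $x_1\neq0$ is regular for $U$. If not, the rescalings $rU(x_1+rx,r^2t)$ converge along a sequence $r\to0$ to a limit flow $V$. This flow is singular at the origin and again satisfies \eqref{KU}. By \eqref{tiltU} with $y'=x_1$, the argument leading to \eqref{radial} gives $x\times\omega_V(x,0)=0$ at regular points. On the other hand, \eqref{radial} itself gives $x_1\times\omega_V(x,0)=0$ in the limit. So $\omega_V(\cdot,0)$ vanishes at the regular points off the line $\bR x_1$, and by continuity at all regular points. This contradicts Lemma \ref{le:terminal} and proves the claim.

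Thus $\omega_U(\cdot,0)$ is a radial, divergence-free $C^1$ field on $\bR^3\setminus\{0\}$. Such a field has the form $a(x/|x|)\,x/|x|^3$. By Lemma \ref{le:terminal}, $a\not\equiv0$. The convergence \eqref{monopole} is part of Lemma \ref{le:comp}.

Finally, suppose there were singular points $(x_n,0)$ of $u$ with $0\ne x_n\to0$, and take $r_n=|x_n|$. Each $u_n$ would have a singular point on the unit sphere at time $0$. Since this sphere is regular for $U$, Lemma \ref{le:comp} rules this out. Hence the origin is isolated.

\medskip

(B) Assume \eqref{H1}. Since $\dv\omega=0$, we have $\xi\cdot\nabla|\omega|=-|\omega|\dv\xi$, and so
\begin{equation}\label{split}
(\xi\cdot\nabla)\omega=|\omega|\,\kappa-|\omega|(\dv\xi)\,\xi .
\end{equation}
The two terms are orthogonal, so \eqref{K} holds. By Fatou's lemma, $|(\xi\cdot\nabla)\omega|$ at time $0$ is integrable over $B_1\cap\{|\omega(0)|>\Lambda\}$. Its integral over the part of this set in $\{r<|x|<2r\}$ therefore tends to zero with $r$. This integral is scaling-invariant. If the origin were singular, then along a sequence as in \eqref{monopole} its lower limit would be at least
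\[
\int_{1<|x|<2}\frac{2\,|a(x/|x|)|}{|x|^3}\,dx>0 .
\]
Hence the origin is regular.

Assume \eqref{H2}. Then \eqref{K} follows from H\"older's inequality and Lemma \ref{le:L1}. By H\"older's inequality and \eqref{morrey}, for $r\le1$,
\[
\int_{B_r\cap G(t)}|\omega||\kappa|\le\Bigl(\int_{G(t)}|\omega||\kappa|^q\Bigr)^{1/q}\Bigl(\int_{B_r}|\omega|\Bigr)^{1-1/q}\le Cr^{1-1/q}.
\]
This is incompatible with (i), so the origin is regular.

By \eqref{split}, $|(\xi\cdot\nabla)\omega|\le c\,|\omega||\nabla\xi|$, which gives the first special case. If $\kappa$ is bounded on $G(t)$, then \eqref{H2} holds by Lemma \ref{le:L1}.

Suppose now that one of the conditions holds near every point of $\bR^3\times\{0\}$. Then all these points are regular. By \eqref{energy}, $Y((x,0),1)\to0$ as $|x|\to\infty$, so Theorem \ref{th:CKN}(a) bounds $u$ outside a large ball for $t$ near $0$. Hence $u$ is bounded up to $t=0$, and the solution can be continued.
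\end{proof}

\section{Conclusion}

A singularity can be super-critical only if the total curvature of the intense vortex lines is unbounded near it. While this quantity stays bounded, the scale of sparseness has the critical exponent at every fixed level $k$, with no need to let $k\to\infty$. This gives a rigorous form to the filament scenario of \cite{G16,GX}. Regularity follows if, in addition, the curvature does not concentrate or the splay $|\omega|\dv\xi$ stays bounded in $L^1$.

We have not proved that bounded total curvature alone implies regularity. Theorem \ref{th:main}(A) reduces this question to one configuration: a Type I ancient solution whose terminal vorticity is $a(x/|x|)\,x/|x|^3$. The terminal velocity of such a solution is invariant under dilations. A backward uniqueness theorem for these solutions would make them self-similar, and the Liouville theorems of \cite{NRS,Ts} could then be brought to bear. We do not know such a theorem when the terminal data are nonzero and singular.

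\end{document}
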